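\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\dbar}{\overline\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ac}{\mathcal A}
\newcommand{\cc}{\mathcal C}
\newcommand{\gc}{\mathcal G}
\newcommand{\oc}{\mathcal O}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hearing pseudoconvexity: the sharp regularity]{Hearing pseudoconvexity in domains with holes via $\bar\partial$: the sharp boundary regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
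Let $\Omega=\wt\Omega\setminus\ol D$ be a relatively compact domain with holes in a Stein manifold of dimension $n\ge2$. When $D$ has Lipschitz boundary, we show that pseudoconvexity of $\wt\Omega$ and $D$ is equivalent to a gap at $0$ in the spectrum of the $\dbar$-Neumann Laplacian of $\Omega$. This proves a conjecture of Fu, Laurent-Thi\'ebaut and Shaw. No smoothness of $b\wt\Omega$ is needed, and the gap implies pseudoconvexity without any smoothness of $bD$. The Lipschitz condition is sharp: for every weaker modulus of continuity there is a pseudoconvex hole with that regularity for which the gap closes in every degree $q\le n-1$. The main step is the construction, on any pseudoconvex Lipschitz domain, of one linear solution operator for $\dbar$ that is bounded on $W^s$ for all $s>0$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By H\"ormander's theorem \cite{Ho65}, the $L^2$-Dolbeault cohomology of a bounded pseudoconvex domain vanishes in positive degrees, however rough the boundary may be. Conversely, arguments going back to Laufer \cite{Lau} show that this vanishing characterizes pseudoconvexity among domains that are the interior of their closure (see \cite{Fu}). The known results with regularity up to the boundary ask more of the domain. Kohn \cite{Ko} solved $\dbar$ in the Sobolev spaces $W^s$ and in $C^\infty(\ol D)$ when $D$ is pseudoconvex with smooth boundary. Michel and Shaw \cite{MS} obtained smooth solutions on piecewise smooth domains. Estimates in $W^1$ are known for $C^2$ and $C^{1,1}$ boundaries (\cite{Har}, \cite{CH1}). Whether they hold on every pseudoconvex Lipschitz domain is Problem~3 in Shaw's survey \cite{Sh25}.

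These questions are tied to the $L^2$ theory of an annulus $\Omega=\wt\Omega\setminus\ol D$ between two pseudoconvex domains. Shaw \cite{Sh85} obtained $L^2$ estimates on $\Omega$ for smooth boundaries, and the link with $W^1$ estimates on the hole was developed in \cite{LS,CLS,FLS,CH2}. Fu, Laurent-Thi\'ebaut and Shaw \cite{FLS} showed that pseudoconvexity of $\wt\Omega$ and $D$ can be read off from the spectrum of the $\dbar$-Neumann Laplacian of $\Omega$, provided $b\wt\Omega$ is Lipschitz and $bD$ is $C^2$. They conjectured that it is enough for $bD$ to be Lipschitz \cite[Remark~5.10]{FLS}. The best general result known to us is that of Chakrabarti and Harrington \cite{CH1}, who allow $C^{1,1}$ holes. Closed range in $L^2_{0,1}$ for special Lipschitz holes, such as products and intersections of smooth domains, is proved in \cite{CLS}.

In this paper we prove the conjecture and show that it is optimal. Suppose that $\wt\Omega$ and $D$ are the interiors of their closures, and that $\Omega$ and the exterior of $\wt\Omega$ are connected. If $bD$ is Lipschitz, then $\wt\Omega$ and $D$ are both pseudoconvex if and only if $0$ lies outside the spectrum on $(p,q)$-forms for $1\le q\le n-2$ (when $n\ge3$), or is not a limit point of the spectrum on $(p,1)$-forms (when $n=2$). Nothing more is assumed about $b\wt\Omega$, and the ``if'' part needs nothing more about $bD$ either (Theorem~\ref{main}). On the other hand, let $\omega$ be any modulus of continuity with $\omega(t)/t\to\infty$ as $t\to0$. We construct a pseudoconvex hole whose boundary has modulus of continuity $\omega$ and for which $0$ is a limit point of the spectrum in every degree $q\le n-1$ (Theorem~\ref{sharp}). In particular, the characterization fails for a hole that is H\"older of every exponent less than $1$.

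The positive result rests on Theorem~\ref{sobolev}: on a pseudoconvex Lipschitz domain there is a linear solution operator for $\dbar$ that is bounded on $W^s$ for all $s>0$ at once. This answers Problem~3 of \cite{Sh25} and extends Kohn's $C^\infty(\ol D)$ theorem to Lipschitz domains. Kohn's operators depend on $s$; the preprint \cite{Eh} addresses independence of $s$ for smooth domains in $\C^2$.

The proof uses Kohn's weights $e^{-t\varphi}$, together with the idea of summing solutions on shrinking neighborhoods of $\ol D$, which goes back to Dufresnoy \cite{Du}. In general $\ol D$ has no basis of pseudoconvex neighborhoods. It does have such neighborhoods locally, namely translates of $D$. Patching the local solutions produces an error of relative size $t^{-1/2}$, while the neighborhood shrinks by a factor that does not depend on $t$. The error can therefore be removed by iteration.

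The paper is organized as follows. Section~2 collects the facts on duality and spectra that we use. Section~3 contains the Sobolev estimates on the hole. In Section~4 we characterize pseudoconvexity of $\wt\Omega$ and $D$ by the $L^2$ cohomology of $\Omega$. In Section~5 we pass to the spectrum and construct the counterexamples.

\section{Dolbeault cohomology and $L^2$ duality}

Throughout, $X$ is a connected Stein manifold of dimension $n\ge2$ with a hermitian metric. Let $G\subset\subset X$ be open. We call $G$ \emph{fat} if it is the interior of $\ol G$, and \emph{pseudoconvex} if its components are Stein. By \cite{DG}, pseudoconvexity is a local condition. If it fails, there is a biholomorphically embedded polydisc $P\not\subset G$ that has a Hartogs figure contained in $G$.

Let $\dbar_{p,q}\colon L^2_{p,q}(G)\to L^2_{p,q+1}(G)$ be the maximal realization of $\dbar$, with domain $\ac^{p,q}(G)$. Let $\ac_c^{p,q}(G)$ be the closure of the test forms in the graph norm, and let $\dbar_c$ be the restriction of $\dbar$ to it. The cohomology groups of the two complexes are denoted by $H^{p,q}_{L^2}(G)$ and $H^{p,q}_{c,L^2}(G)$. If $G\subset G'$, extension by zero makes $\ac_c(G)$ a subcomplex of $\ac_c(G')$. Recall that a range of finite codimension in the next kernel is closed.

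\begin{prop}[$L^2$ Serre duality \cite{CS}]\label{serre}
Under the pairing $\int_Gf\wedge g$, the transpose of $\dbar_{p,q-1}$ is $\pm\dbar_c$ acting on $(n-p,n-q)$-forms. Hence one of these operators has closed range if and only if the other does, and the closure of the range of each is the annihilator of the kernel of the other. If $\dbar_{p,q-1}$ and $\dbar_{p,q}$ have closed range, then $H^{p,q}_{L^2}(G)$ and $H^{n-p,n-q}_{c,L^2}(G)$ are dual.
\end{prop}

\begin{prop}[H\"ormander]\label{horm}
Let $q\ge1$.

(i) Let $P\subset\C^n$ be open and pseudoconvex, and let $\phi\in C^2(P)$ have complex Hessian at least $\lambda I$, where $\lambda>0$. Every $\dbar$-closed $g\in L^2_{p,q}(P,e^{-\phi})$ equals $\dbar u$ for some $u$ with $\int|u|^2e^{-\phi}\le 2\lambda^{-1}\int|g|^2e^{-\phi}$.

(ii) If $G\subset\subset X$ is pseudoconvex, then $H^{p,q}_{L^2}(G)=0$.
\end{prop}

See \cite[Lemma~4.4.1]{Ho90} and \cite[Chapter~VIII]{De}. For pseudoconvex $G$ it follows that $H^{n-p,r}_{c,L^2}(G)=0$ for $r\le n-1$, and that the range of $\dbar_c$ in $L^2_{n-p,n}(G)$ is the annihilator of the $L^2$ holomorphic $p$-forms. For arbitrary $G$, extension by zero to a larger pseudoconvex domain shows that $\dbar_{p,n-1}$ is onto.

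Let $\square_{p,q}$ be the $\dbar$-Neumann Laplacian of $G$, with spectrum $\sigma$ and essential spectrum $\sigma_e$.

\begin{prop}[see {\cite[Proposition~5.5]{FLS}}]\label{spectral}
The point $0$ is not a limit point of $\sigma(\square_{p,q})$ if and only if $\dbar_{p,q-1}$ and $\dbar_{p,q}$ have closed range. We have $0\notin\sigma_e(\square_{p,q})$, respectively $0\notin\sigma(\square_{p,q})$, if and only if in addition $H^{p,q}_{L^2}(G)$ is finite dimensional, respectively trivial.
\end{prop}

We use three more classical facts. A $\dbar$-closed $(p,1)$-current with compact support in $X$ is $\dbar$ of a current with compact support. Consequently, if $K\subset G$ is compact and $G\setminus K$ is connected, holomorphic $p$-forms on $G\setminus K$ extend to $G$ (the Hartogs phenomenon). Finally, every smooth $(p,n)$-form on a connected noncompact $n$-dimensional complex manifold is $\dbar$-exact \cite{Ma}.

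If $D\subset\subset X$ has Lipschitz boundary, $W^s(D)$ denotes the space of restrictions to $D$ of the $L^2$-Sobolev space of order $s$. Stein's extension operator \cite[Chapter~VI]{St} is bounded on $W^s(D)$ for all $s\ge0$. For an integer $m$ and any open set $U\subset\subset X$, the norm of $W^m(U)$ is the usual one, involving all derivatives of order at most $m$.

\section{Sobolev estimates on pseudoconvex Lipschitz domains}

In this section $D\subset\subset X$ is a pseudoconvex open set with Lipschitz boundary, and $p$ is fixed.

\subsection{Local pseudoconvex neighborhoods}
Let $B_R$ be the ball of radius $R$ about $0$ in $\C^n$. Choose finitely many holomorphic charts, indexed by $j$ and defined near $\ol B_4$, such that the copies of $B_1$ cover $\ol D$. Since $bD$ is Lipschitz, we can arrange that in the $j$th chart there is an open convex cone $\cc_j$ with
\[
(\ol D\cap B_3)+(\cc_j\cap B_1)\subset D .
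\]
Let $A\ge1$ be a constant comparing the Euclidean distances in the charts with the Riemannian distance. Choose $v_j$ such that the ball of radius $A+2$ about $v_j$ lies in $\cc_j$. Put
\[
c=(2+A\max_j|v_j|)^{-1},\qquad r_l=c^lr_0,\qquad U_l=\{x\in X:\dist(x,D)<r_l\}
\]
for $l\ge0$, where $r_0\le1$ is small and fixed. Choose smooth functions $\chi_j$, compactly supported in the copies of $B_1$, with $\sum\chi_j=1$ on $U_0$.

In the $j$th chart, each $z\in U_l\cap B_1$ lies within $Ar_l$ of a point of $D\cap B_2$. Therefore
\begin{align}
&z+r_lv_j+y\in D\quad\text{if } |y|\le r_l,\label{cone1}\\
&z+y\in D\quad\text{if } y\in r_lv_j+\ol\cc_j\text{ and }|y|\le1/4.\label{cone2}
\end{align}
The open set
\[
P_{j,l}=\{z\in B_2: z+r_{l+1}v_j\in D\}
\]
is pseudoconvex, and it is contained in $U_l$ by the choice of $c$. By \eqref{cone1}, it contains the closed ball of radius $r_{l+1}$ about every point of $U_{l+1}\cap B_1$.

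Fix a smooth strictly plurisubharmonic function $\varphi$ on $X$ with $0\le\varphi\le1$ on all the copies of $B_4$. Write $\|g\|_{U,t}^2=\int_U|g|^2e^{-t\varphi}$. This norm decreases as $t$ increases, and $\|g\|_{L^2(U)}\le e^{t/2}\|g\|_{U,t}$.

\begin{lem}\label{homotopy}
Let $l\ge0$ and $1\le t\le l+1$. For $q\ge1$ there are linear maps $T\colon L^2_{p,q}(U_l)\to L^2_{p,q-1}(U_{l+1})$ and $R\colon L^2_{p,q}(U_l)\to L^2_{p,q}(U_{l+1})$ such that
\begin{equation}\label{hom}
g=\dbar Tg+T\dbar g+Rg\quad\text{on }U_{l+1},\qquad g\in\ac^{p,q}(U_l).
\end{equation}
For $Y=T$ or $Y=R$ and every integer $m\ge1$,
\begin{align}
\|Yg\|_{U_{l+1},t}&\le Ct^{-1/2}\|g\|_{U_l,t},\label{small}\\
\|Yg\|_{W^m(U_{l+1})}&\le C_m\big(r_l^{-m}e^{t/2}\|g\|_{U_l,t}+r_l\|g\|_{W^m(U_l)}\big).\label{smooth}
\end{align}
The constants do not depend on $l$ or $t$.
\end{lem}

\begin{proof}
We work in the $j$th chart with the Euclidean metric, and put $r=r_{l+1}$. In $L^2(P_{j,l},e^{-t\varphi})$, let $\Pi$ be the orthogonal projection onto $\ker\dbar$, and let $Kg$ be the minimal solution of $\dbar u=\Pi g$. By Proposition~\ref{horm}(i), $\|K\|\le Ct^{-1/2}$. If $g$ is in the domain of $\dbar$, then $K\dbar g=g-\Pi g$, so that $g=\dbar Kg+K\dbar g$.

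Let $\varrho\in C_c^\infty(B_1)$ be radial with integral $1$. By Newton's theorem, the Newtonian potential $E$ with $\Delta E=\delta_0-\varrho$ is supported in $\ol B_1$. Also $\nabla E\in L^1$. Put $\varrho_r(z)=r^{-2n}\varrho(z/r)$, $E_r(z)=r^{2-2n}E(z/r)$ and
\[
Hg=4\sum_{\nu=1}^n\frac{\partial E_r}{\partial z_\nu}*\Big(\frac{\partial}{\partial\bar z_\nu}\,\lrcorner\,g\Big).
\]
Then $\dbar Hg+H\dbar g=\Delta E_r*g=g-\varrho_r*g$. The kernel of $H$ is supported in $\ol B_r$ and has $L^1$ norm at most $Cr$. Thus $T_jg=\varrho_r*Kg+Hg$ is defined on $U_{l+1}\cap B_1$, and there
\[
\dbar T_jg+T_j\dbar g=g .
\]
Since $tr\le1$, the weight $e^{-t\varphi}$ varies by a bounded factor on balls of radius $r$. Young's inequality then shows that $T_j$ has weighted norm at most $C(t^{-1/2}+r)\le C't^{-1/2}$. Putting derivatives on $\varrho_r$ in the first term and on $g$ in the second shows that $T_j$ satisfies the analogue of \eqref{smooth}. Now set
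\[
T=\sum_j\chi_jT_j,\qquad R=-\sum_j\dbar\chi_j\wedge T_j .
\]
The $\chi_j$ are fixed and the weight is the same in all charts, so \eqref{hom}--\eqref{smooth} follow.
\end{proof}

\subsection{The iteration}
Fix an integer $m\ge1$. It enters the estimates below but not the constructions. Put
\[
|g|_l=\|g\|_{L^2(U_l)}+r_l^m\|g\|_{W^m(U_l)} .
\]
For forms $g_l$ on $U_l$, $l\ge k$, we write $g_l=O_k(b)$ if
\[
|g_l|_l\le C_{m,N}\,b\,2^{-N(l-k)}\qquad\text{for all }l\ge k\text{ and all }N,
\]
with constants independent of $k$, $b$ and the forms under consideration.

\begin{lem}\label{iteration}
Let $k\ge0$ and $q\ge1$. To each sequence $\Phi_l\in\ac^{p,q}(U_l)$, $l\ge k$, one can assign linearly a sequence $u_l\in\ac^{p,q-1}(U_l)$, $l\ge k$, with the following property. Put $\Phi_{k-1}=0$ and $u_{k-1}=0$. If
\[
\Phi_l-\Phi_{l-1}=O_k(b)\quad\text{and}\quad\dbar\Phi_l=O_k(b),
\]
then
\[
u_l-u_{l-1}=O_k(b)\quad\text{and}\quad\Phi_l-\dbar u_l=O_k(b).
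\]
In that case $\Phi_l$ and $u_l$ converge in $W^m(D)$, their limits satisfy $\dbar u_\infty=\Phi_\infty$, and
\begin{equation}\label{limit}
\|u_\infty\|_{L^2(D)}+r_k^m\|u_\infty\|_{W^m(D)}\le C_mb.
\end{equation}
\end{lem}

\begin{proof}
Let $T_l$ and $R_l$ be the operators of Lemma~\ref{homotopy} with $t=t_l=l-k+1$. Define
\[
u_k=0,\qquad \rho_l=\Phi_l-\dbar u_l,\qquad u_{l+1}=u_l+T_l\rho_l\quad\text{on }U_{l+1}.
\]
Then $\rho_k=\Phi_k$ and $\dbar\rho_l=\dbar\Phi_l$. By \eqref{hom},
\begin{equation}\label{rec}
\rho_{l+1}=R_l\rho_l+(\Phi_{l+1}-\Phi_l)+T_l\dbar\Phi_l .
\end{equation}

We use the following elementary fact. Suppose that nonnegative numbers satisfy $x_{i+1}\le\eps_ix_i+y_i$ for $i\ge0$, where $\eps_i\to0$. Then
\[
\sup_i2^{Ni}x_i\le C\big(x_0+\sup_i2^{Ni}y_i\big),
\]
where $C$ depends only on $N$ and $(\eps_i)$. Indeed, $2^N\eps_i\le1/2$ for all but finitely many $i$.

Apply this first with $i=l-k$ and $x_i=\|\rho_l\|_{U_l,t_l}$. Since $t_{l+1}>t_l$, \eqref{rec} and \eqref{small} give the required inequality with $\eps_i=C(i+1)^{-1/2}$ and $y_i\le C_{m,N}b2^{-Ni}$. As $N$ is arbitrary and $e^{t_l/2}\le2^{i+1}$, we get
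\[
\|\rho_l\|_{L^2(U_l)}\le e^{t_l/2}\|\rho_l\|_{U_l,t_l}\le C_{m,N}\,b\,2^{-Ni}\qquad\text{for all }N.
\]
Next take $x_i=r_l^m\|\rho_l\|_{W^m(U_l)}$. By \eqref{rec}, \eqref{smooth} and the bound just proved, the inequality holds with $\eps_i=C_m2^{-i}$, because $r_l\le2^{-i}$, and again with $y_i\le C_{m,N}b2^{-Ni}$. Hence $\rho_l=O_k(b)$. Applying \eqref{small} and \eqref{smooth} to $T_l\rho_l$ gives $u_l-u_{l-1}=O_k(b)$. The remaining assertions follow by summing over $l$, with $N$ chosen so that $2^{N-1}\ge c^{-m}$.
\end{proof}

\subsection{Approximation and the solution operator}
We smooth forms with the cone-supported kernels of Rychkov \cite{Ry}, which Shi and Yao \cite{SY} have used for $\dbar$ on strictly pseudoconvex domains.

\begin{lem}\label{approx}
There are linear maps $f\mapsto F_l$, $l\ge0$, from $\dbar$-closed forms in $L^2_{p,q}(D)$ to smooth $(p,q)$-forms on $U_l$, with the following property. Put $F_{-1}=0$ and $\beta_l=|F_l-F_{l-1}|_l+|\dbar F_l|_l$. If $0<s<m$ and $f\in W^s(D)$, then $F_l\to f$ in $L^2(D)$ and
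\[
\sum_{l\ge0}r_l^{-2s}\beta_l^2\le C_{s,m}\|f\|^2_{W^s(D)} .
\]
\end{lem}

\begin{proof}
There is a Schwartz function $\psi$ on $\R$, supported in $[1,\infty)$, with integral $1$ and with all moments of positive order equal to $0$. One may take the function of \cite[Chapter~VI, \S3.2]{St} and smooth it by multiplicative convolution with a bump function supported in $(1,2)$. Write $v_j$ as the sum of a real basis of $\C^n$ consisting of vectors in $\cc_j$. A normalized tensor product of copies of $\psi$ in this basis is a Schwartz function $\psi_j$, supported in $v_j+\ol\cc_j$, with the same moment properties. Let $\theta\in C_c^\infty(B_{1/4})$ equal $1$ near $0$. In the $j$th chart put
\[
S_{j,l}f(z)=\int f(z+y)\,\theta(y)\,r_l^{-2n}\psi_j(y/r_l)\,dV(y),\qquad z\in U_l\cap B_1 .
\]
By \eqref{cone2}, only values of $f$ in $D$ occur. So $S_{j,l}f$ is smooth and $\dbar$-closed. Define $F_l=\sum_j\chi_jS_{j,l}f$.

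Let $\mu_l(\xi)$ be the Fourier multiplier of $S_{j,l}$, and let $\langle\xi\rangle=1+|\xi|$. Omitting $\theta$ changes the kernel by $O(r_l^N)$ in every Schwartz seminorm, for every $N$. The moment conditions and the decay of $\widehat\psi_j$ therefore give
\[
|1-\mu_l(\xi)|+(r_l\langle\xi\rangle)^m|\mu_l(\xi)|\le C_m\min(1,r_l\langle\xi\rangle)^m .
\]
For $0<s<m$ we have $\sum_lr_l^{-2s}\min(1,r_l\langle\xi\rangle)^{2m}\le C\langle\xi\rangle^{2s}$. Let $\wt f$ be the Stein extension of $f$, and put
\[
\gamma_l=\sum_j\Big(\|S_{j,l}f-\wt f\|_{L^2(U_l\cap B_1)}+r_l^m\|S_{j,l}f\|_{W^m(U_l\cap B_1)}\Big).
\]
Apply Plancherel's theorem to $\wt f$ multiplied by a cut-off function equal to $1$ on $B_2$. This gives $\sum r_l^{-2s}\gamma_l^2\le C\|f\|_{W^s(D)}^2$. On $U_l$ we have
\[
F_l-\wt f=\sum_j\chi_j(S_{j,l}f-\wt f),\qquad
\dbar F_l=\sum_j\dbar\chi_j\wedge S_{j,l}f=\sum_j\dbar\chi_j\wedge(S_{j,l}f-\wt f).
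\]
Hence $F_l\to f$ in $L^2(D)$. Moreover $\beta_l\le C(\gamma_l+\gamma_{l-1})$ for $l\ge1$, and $\beta_0\le C(\gamma_0+\|f\|_{L^2(D)})$.
\end{proof}

\begin{thm}\label{sobolev}
Let $D\subset\subset X$ be a pseudoconvex open set with Lipschitz boundary, and let $0\le p\le n$ and $1\le q\le n$. There is a linear operator $\mathcal S$, defined on the $\dbar$-closed forms in $\bigcup_{s>0}W^s_{p,q}(D)$, such that
\[
\dbar\mathcal Sf=f\qquad\text{and}\qquad\|\mathcal Sf\|_{W^s(D)}\le C_s\|f\|_{W^s(D)}\quad\text{for every }s>0 .
\]
In particular, if $f$ is smooth on $\ol D$, so is $\mathcal Sf$.
\end{thm}

\begin{proof}
Let $f\in W^s(D)$ be $\dbar$-closed, take $m>s$, and let $F_k$ and $\beta_k$ be as in Lemma~\ref{approx}. We apply Lemma~\ref{iteration} twice for each $k\ge0$.

First apply it to the constant sequence $\Phi_l=\dbar F_k$, $l\ge k$. We obtain $(p,q)$-forms $w^k_l$, equal to zero if $q=n$, with
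\[
w_l^k-w^k_{l-1}=O_k(\beta_k),\qquad\dbar(F_k-w_l^k)=O_k(\beta_k).
\]
Put $w^{-1}_l=0$, $\beta_{-1}=0$ and $b_k=\beta_k+\beta_{k-1}$. The sequence
\[
\Phi_l^k=(F_k-w_l^k)-(F_{k-1}-w_l^{k-1}),\qquad l\ge k,
\]
then satisfies the hypotheses of Lemma~\ref{iteration} with $b=b_k$. So there is a form $u^k$ on $D$, depending linearly on $f$, with
\[
\dbar u^k=\Phi^k_\infty,\qquad\|u^k\|_{L^2(D)}+r_k^m\|u^k\|_{W^m(D)}\le C_mb_k .
\]
Define $\mathcal Sf=\sum_ku^k$. This definition involves neither $s$ nor $m$.

To estimate the sum, extend each $u^k$ by Stein's operator and localize in a chart. By the Cauchy--Schwarz inequality,
\[
\Big|\sum_k\widehat{u^k}(\xi)\Big|^2\le
\Big(\sum_k\frac{r_k^{2s}}{(1+r_k\langle\xi\rangle)^{2m}}\Big)
\Big(\sum_kr_k^{-2s}(1+r_k\langle\xi\rangle)^{2m}|\widehat{u^k}(\xi)|^2\Big).
\]
The first factor is at most $C\langle\xi\rangle^{-2s}$. Hence the series converges in $W^s(D)$, and
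\[
\|\mathcal Sf\|^2_{W^s(D)}\le C\sum_kr_k^{-2s}b_k^2\le C'\|f\|_{W^s(D)}^2 .
\]
Finally, $\dbar(u^0+\dots+u^k)=F_k-w^k_\infty$. This tends to $f$ in $L^2(D)$, since $\|w^k_\infty\|_{L^2(D)}\le C\beta_k\to0$ by \eqref{limit}.
\end{proof}

\section{Characterization of pseudoconvexity by $L^2$ Dolbeault cohomology}

In this section $\wt\Omega\subset\subset X$ is a domain, $D\subset\subset\wt\Omega$ is open, and $\Omega=\wt\Omega\setminus\ol D$.

\subsection{Sufficient condition}
The passage from $W^1$ estimates on $D$ to $L^2$ estimates on $\Omega$ follows \cite[Theorem~4.8]{FLS}. We give the argument because $b\wt\Omega$ is arbitrary here.

\begin{thm}\label{vanish}
Suppose that $\wt\Omega$ and $D$ are pseudoconvex and that $D$ has Lipschitz boundary. Then $\dbar$ has closed range on $\Omega$ in every bidegree, and $H^{p,q}_{L^2}(\Omega)=0$ for $0\le p\le n$ and $1\le q\le n-2$.
\end{thm}

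\begin{proof}
Let $2\le r\le n$, and let $g\in\ac_c^{n-p,r}(\Omega)$ be $\dbar$-closed. If $r=n$, assume also that $g$ annihilates the $L^2$ holomorphic $p$-forms on $\Omega$. Since $\dbar_{p,n-1}$ is onto, Proposition~\ref{serre} reduces the theorem to showing that $g\in\dbar\ac_c^{n-p,r-1}(\Omega)$.

Extend $g$ by zero. As $\wt\Omega$ is pseudoconvex, $g=\dbar v$ for some $v\in\ac_c^{n-p,r-1}(\wt\Omega)$, which we take orthogonal to the kernel of $\dbar_c$. Then $v$ is annihilated by the formal adjoint of $\dbar$, so $v\in W^1_{\rm loc}(\wt\Omega)$ by interior ellipticity. The form $v$ is $\dbar$-closed on $D$, and $r-1\ge1$. By Theorem~\ref{sobolev}, $v=\dbar h$ on $D$ with $h\in W^1(D)$. Extend $h$ to a $W^1$ form with compact support in $\wt\Omega$. Then $v'=v-\dbar h$ belongs to $\ac_c(\wt\Omega)$, vanishes on $D$, and satisfies $\dbar v'=g$.

It remains to check that $v'\in\ac_c(\Omega)$. Let $\chi_j$ be as in Section~3, with the charts contained in $\wt\Omega$. The form $(1-\sum\chi_j)v'$ lies in $\ac_c(\Omega)$, as one sees by multiplying approximating test forms by $1-\sum\chi_j$. By the cone condition, the translate $(\chi_jv')(z+\eps v_j)$ has compact support in $\Omega$ for small $\eps>0$. It converges to $\chi_jv'$ in the graph norm as $\eps\to0$, and it can be mollified.
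\end{proof}

\subsection{Necessary condition for the outer boundary}
From now on we assume that
\begin{equation}\label{top}
\wt\Omega\text{ and }D\text{ are fat},\qquad\Omega\text{ and }X\setminus\ol{\wt\Omega}\text{ are connected}.
\end{equation}
We fix $p$ and consider the condition
\begin{equation}\label{H}
\dim H^{p,q}_{L^2}(\Omega)<\infty\ \ (1\le q\le n-2),\qquad H^{p,n-1}_{L^2}(\Omega)\text{ is Hausdorff}.
\end{equation}
It implies that $\dbar_{p,q}$ has closed range for every $q$.

The next two lemmas recast the argument of Laufer \cite{Lau}, which is also used in \cite{Fu,FLS}, in terms of the Koszul complex. Say that an open set $G$ \emph{omits} a point $a\in X$ if, for some $p$, there is an identity $\sum h_jg_j=\tau$ on $G$ in which the $g_j$ are holomorphic $p$-forms on $G$, the $h_j\in\oc(X)$ vanish at $a$, and $\tau$ is a holomorphic $p$-form on $X$ with $\tau(a)\ne0$.

\begin{lem}\label{omit}
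A fat open set $G\subset\subset X$ that omits all but finitely many points of $X\setminus\ol G$ is pseudoconvex.
\end{lem}

\begin{proof}
Otherwise there is a polydisc $P\not\subset G$ with a Hartogs figure in $G$. Since $G$ is fat, the open set $P\setminus\ol G$ is nonempty, so it contains an omitted point $a$. The $g_j$ extend from the Hartogs figure to $P$. The identity $\sum h_jg_j=\tau$ persists on $P$, which is absurd at $a$.
\end{proof}

\begin{lem}\label{koszul}
Let $K\subset X$ be compact, and let $(A^\bullet,\dbar)$ be a complex of $\oc(X)$-modules. Let $\iota$ be an $\oc(X)$-linear chain map into $A^\bullet$ from the complex of germs along $K$ of smooth $(p,\bullet)$-forms. Assume that

(i) $H^q(A^\bullet)$ is finite dimensional for $1\le q\le n-2$;

(ii) $\iota\alpha$ is exact whenever $a\notin K$ and $\alpha$ is a smooth $\dbar$-closed $(p,n-1)$-form on $X\setminus\{a\}$.

\noindent Then for all but finitely many $a\notin K$ there are closed elements $g_j\in A^0$, functions $h_j\in\oc(X)$ vanishing at $a$, and a holomorphic $p$-form $\tau$ on $X$ with $\tau(a)\ne0$, such that $\sum h_jg_j=\iota\tau$.
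\end{lem}

\begin{proof}
The ideal of $\oc(X)$ that annihilates the groups in (i) has finite codimension. Point evaluations on $\oc(X)$ are linearly independent, so this ideal has only finitely many common zeros. Let $a\notin K$ not be one of them, and choose $b$ in the ideal with $b(a)\ne0$. Choose $h_1,\dots,h_N\in\oc(X)$ whose only common zero is $a$, and a holomorphic $p$-form $\tau_0$ on $X$ with $\tau_0(a)\ne0$.

Let $\delta$ denote contraction with $(h_1,\dots,h_N)$ on $\Lambda^\bullet\C^N$. It commutes with $\dbar$, and it is exact on smooth $\Lambda^\bullet\C^N$-valued forms on $X\setminus\{a\}$. We can therefore choose successively smooth $\Lambda^{k+1}\C^N$-valued $(p,k)$-forms $\alpha_k$ on $X\setminus\{a\}$ with
\[
\delta\alpha_0=\tau_0,\qquad\delta\alpha_k=\dbar\alpha_{k-1}\quad(1\le k\le n).
\]
Write $\alpha_n=\dbar\gamma$ on $X\setminus\{a\}$, and replace $\alpha_{n-1}$ by $\alpha_{n-1}-\delta\gamma$. This makes $\alpha_{n-1}$ closed and leaves $\delta\alpha_{n-1}$ unchanged. By (ii), $\iota\alpha_{n-1}=\dbar\eta$ for some $\eta$.

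We now construct closed elements $e_k\in A^k\otimes\Lambda^{k+1}\C^N$ with $\delta e_k=b^{n-2-k}\iota\delta\alpha_k$, by descending induction on $k$. Start with $e_{n-2}=\iota\alpha_{n-2}-\delta\eta$. Given $e_k$ with $k\ge1$, write $be_k=\dbar\eta_k$ and put $e_{k-1}=b^{n-1-k}\iota\alpha_{k-1}-\delta\eta_k$. The components of $e_0$ are the required $g_j$, with $\tau=b^{n-2}\tau_0$.
\end{proof}

\begin{prop}\label{outer}
Under \eqref{top} and \eqref{H}, $\wt\Omega$ is pseudoconvex.
\end{prop}

\begin{proof}
We apply Lemma~\ref{koszul} with $K=\ol{\wt\Omega}$, $A^\bullet=\ac^{p,\bullet}(\Omega)$ and $\iota$ the restriction map. Only (ii) needs proof. Let $g\in\ac_c^{n-p,1}(\Omega)$ be $\dbar$-closed. Its extension by zero is $\dbar v$ for a current $v$ with compact support in $X$. On the connected set $X\setminus K$, the current $v$ is holomorphic and vanishes outside a compact subset of $X$, so it vanishes identically. For $\alpha$ as in (ii) we get
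\[
\int_\Omega g\wedge\alpha=\pm\langle v,\dbar\alpha\rangle=0 .
\]
By Proposition~\ref{serre}, $\alpha|_\Omega$ lies in the closure of the range of $\dbar_{p,n-2}$, and this range is closed.

The forms $g_j$ given by Lemma~\ref{koszul} are holomorphic on $\Omega$. They extend to $\wt\Omega$ by the Hartogs phenomenon, and Lemma~\ref{omit} applies.
\end{proof}

\subsection{Necessary condition for the inner boundary}
A rough hole may have no Sobolev extension operator. We therefore replace $W^1(D)$ by a quotient complex, in the spirit of the exact sequences of \cite{CH2}.

\begin{prop}\label{inner}
Under \eqref{top} and \eqref{H}, $D$ is pseudoconvex.
\end{prop}

\begin{proof}
Put $K=\ol D$ and $A^r=\ac_c^{n-p,r}(\wt\Omega)/\ac_c^{n-p,r}(\Omega)$. For a smooth $(n-p,r)$-form $\alpha$ near $K$, let $\iota\alpha$ be the class of $\theta\alpha$, where $\theta$ is a cut-off function equal to $1$ near $K$. This class does not depend on $\theta$, and $\iota$ is an $\oc(X)$-linear chain map.

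By Proposition~\ref{outer}, $H^{n-p,r}_{c,L^2}(\wt\Omega)=0$ for $r\le n-1$. For these $r$, the connecting map
\[
H^r(A^\bullet)\to H^{n-p,r+1}_{c,L^2}(\Omega),\qquad[v]\mapsto[\dbar v],
\]
is therefore injective. For $1\le r\le n-2$ its target is finite dimensional, by \eqref{H} and Proposition~\ref{serre}.

Let $r=n-1$. Every $L^2$ holomorphic $p$-form $\tau$ on $\Omega$ extends to one on $\wt\Omega$, so
\[
\int_\Omega\tau\wedge\dbar v=\int_{\wt\Omega}\tau\wedge\dbar v=0 .
\]
Since $\dbar_{p,0}$ has closed range on $\Omega$, Proposition~\ref{serre} gives $[\dbar v]=0$. Thus $H^{n-1}(A^\bullet)=0$.

Lemma~\ref{koszul} now applies, with $n-p$ in place of $p$. Restriction to $D$ is well defined on $A^0$ and sends closed elements to holomorphic forms. We conclude by Lemma~\ref{omit}.
\end{proof}

\section{Hearing pseudoconvexity}

\subsection{The spectral characterization}

\begin{thm}\label{main}
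Let $X$ be a hermitian Stein manifold of dimension $n\ge2$. Let $\wt\Omega\subset\subset X$ be a domain and $D\subset\subset\wt\Omega$ an open set, each equal to the interior of its closure. Assume that $\Omega=\wt\Omega\setminus\ol D$ and $X\setminus\ol{\wt\Omega}$ are connected. Fix $0\le p\le n$, and consider the following assertions, where $\square_{p,q}$ is the $\dbar$-Neumann Laplacian of $\Omega$.

(i) $\wt\Omega$ and $D$ are pseudoconvex.

(ii) There is $C>0$ such that $\sigma(\square_{p,q})\subset[C,\infty)$ for $1\le q\le n-2$ and $\sigma(\square_{p,n-1})\cap(0,C)=\emptyset$.

(iii) If $n\ge3$, then $0\notin\sigma_e(\square_{p,q})$ for $1\le q\le n-2$. If $n=2$, then $0$ is not a limit point of $\sigma(\square_{p,1})$.

\noindent Then (ii) implies (iii), and (iii) implies (i). If $D$ has Lipschitz boundary, the three assertions are equivalent.
\end{thm}

\begin{proof}
Clearly (ii) implies (iii). By Proposition~\ref{spectral}, (iii) implies \eqref{H}, and then (i) follows from Propositions~\ref{outer} and \ref{inner}. If $bD$ is Lipschitz, (i) implies (ii) by Theorem~\ref{vanish} and Proposition~\ref{spectral}.
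\end{proof}

\subsection{Sharpness of the Lipschitz condition}
Let $\omega\colon[0,\infty)\to[0,\infty)$ be continuous and nondecreasing, with $\omega(0)=0$. We say that $bD$ has \emph{modulus of continuity $\omega$} if $D$ is locally, in suitable real orthonormal coordinates, the region above the graph of a function whose modulus of continuity is $O(\omega)$.

The counterexample is obtained by cutting thin grooves into a flat piece of the boundary of a convex domain. The grooves follow complex hypersurfaces, which are spread out over the center of a ball and overlap heavily near its edge. The next lemma supplies these hypersurfaces. It is a holomorphic variant of the constructions of Besicovitch type for sets with prescribed projections (compare \cite{Fa}).

For a finite family $\gc$ of entire functions on $\C^d$, put
\[
I_\eta(\zeta)=\bigcup_{g\in\gc}\,[\re g(\zeta)-\eta,\ \re g(\zeta)+\eta]\subset\R ,
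\]
and let $|I_\eta(\zeta)|$ be the measure of this set.

\begin{lem}\label{overlap}
Given $d\ge1$ and $\delta>0$, there are $\eta\in(0,1]$ and a nonempty finite family $\gc$ of entire functions, bounded by $1$ on $\{|\zeta|\le3\}$, such that
\[
\int_{1/2\le|\zeta|\le1}|I_{2\eta}(\zeta)|\,dV\le\delta\int_{|\zeta|\le1/2}|I_\eta(\zeta)|\,dV .
\]
\end{lem}

\begin{proof}
The inequality is unchanged when $\gc$ and $\eta$ are multiplied by the same positive number, so we may ignore the bounds by $1$. Let $\ell_1,\dots,\ell_M$, $M=4d$, be the functions $\pm\zeta_\nu$ and $\pm\sqrt{-1}\,\zeta_\nu$, and let $\gamma=(8d)^{-1/2}$. For $\lambda\ge1$ and an integer $N\ge e^{(1+\gamma)\lambda}$, take
\[
\gc=\Big\{\sum_{i=1}^Mj_iN^{-i}e^{\lambda\ell_i}:\ j_i\in\{0,1,\dots,4N\}\Big\},\qquad\eta=2N^{-M}.
\]

Suppose that $|\zeta|\le1/(10\lambda)$. Then $a_i=\re e^{\lambda\ell_i(\zeta)}\in[1/2,2]$. From any number in $[0,2N^{1-i}]$ we can subtract $j_iN^{-i}a_i$, for some $0\le j_i\le4N$, and obtain a number in $[0,2N^{-i}]$. Doing this for $i=1,\dots,M$ shows that $I_\eta(\zeta)\supset[0,2]$. So the integral on the right is at least $c_d\lambda^{-2d}$.

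Suppose that $1/2\le|\zeta|\le1$. Then $\re\ell_i(\zeta)\le-\gamma$ for some $i$. Once $j_1,\dots,j_{i-1}$ are fixed, the corresponding part of $I_{2\eta}(\zeta)$ lies in an interval of radius
\[
4N^{1-i}e^{-\gamma\lambda}+8N^{-i}e^\lambda+2\eta\le16N^{1-i}e^{-\gamma\lambda}.
\]
There are at most $(5N)^{i-1}$ such intervals, so $|I_{2\eta}(\zeta)|\le32\cdot5^Me^{-\gamma\lambda}$. It remains to take $\lambda$ large.
\end{proof}

\begin{thm}\label{sharp}
Let $n\ge2$, and suppose that $\omega(t)/t\to\infty$ as $t\to0$. There are a ball $B\subset\C^n$ and a pseudoconvex domain $D\subset\subset B$, whose boundary has modulus of continuity $\omega$, such that $\Omega=B\setminus\ol D$ is connected and $H^{p,q}_{L^2}(\Omega)$ is not Hausdorff for any $0\le p\le n$ and $1\le q\le n-1$. Consequently, $0$ is a limit point of $\sigma(\square_{p,q})$ for all $p$ and all $0\le q\le n-1$.
\end{thm}

\begin{proof}
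In $\C^n$ it suffices to treat $p=0$. We use coordinates $(z,w)\in\C^{n-1}\times\C$, with $w=x+iy$.

\smallskip
\emph{Step 1: the domain.} Let $D_0$ be the set of points at distance less than $1$ from $\{|z|\le2,\ |x|\le1,\ y=1\}$. It is convex, and
\[
\{|z|\le2,\ |x|\le1,\ 0<y<2\}\subset D_0\subset\{|z|<3,\ y>0\}.
\]
Moreover $D_0\subset\subset B_5$. We take $B=B_6$.

Choose a sequence $(q_k)_{k\ge1}$ that takes each of the values $1,\dots,n-1$ infinitely often. Fix $k$, and write $z=(z',z'')\in\C^{q_k-1}\times\C^{n-q_k}$. Let $\gc$ and $\eta$ be given by Lemma~\ref{overlap} with $d=n-q_k$ and $\delta=1/k$. Put
\[
a=\int_{|z''|\le1/2}|I_\eta(z'')|\,dV>0 .
\]
Choose an integer $m\ge2$ with $m4^{-m}\le a/k$, and put $L=(m+1)/\eta$ and $x_k=4^{-k-1}$. The last parameter $\eps\in(0,1)$ will be chosen small. All of $\gc,\eta,a,m,L,\eps$ depend on $k$. Set
\[
\xi=\frac{w-x_k}{\eps}-im,\qquad\Gamma=\{\xi\in\C:\im\xi\le-L\dist(\re\xi,[-\eta,\eta])\},
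\]
\[
Z_k=\bigcup_{g\in\gc}\{(z,w):\xi-g(z'')\in\Gamma\}.
\]
The complement of $Z_k$ is pseudoconvex, being a finite intersection of preimages of an open subset of $\C$ under entire functions.

Over $\{|z''|\le3\}$ we have $Z_k\cup\{y\le0\}=\{y\le h_k(z'',x)\}$, where
\[
h_k=\eps\max\Big(0,\ \max_{g\in\gc}\Big[m+\im g-L\dist\Big(\frac{x-x_k}\eps-\re g,\ [-\eta,\eta]\Big)\Big]\Big).
\]
Here $0\le h_k\le(m+1)\eps$. By the choice of $L$,
\begin{equation}\label{support}
h_k(z'',x)>0\quad\Longrightarrow\quad(x-x_k)/\eps\in I_{2\eta}(z'')\subset[-3,3].
\end{equation}
Also $h_k$ has a Lipschitz constant $\Lambda$ that does not depend on $\eps$. Choose $t_k>0$ such that $\omega(t)\ge\Lambda t$ for $t\le t_k$. Then fix $\eps$ so small that
\begin{equation}\label{epsilon}
(m+1)\eps\le\omega(t_k),\qquad4m\eps\le x_k,\qquad(8m\eps)^{2m}\le\eps^2a/k .
\end{equation}
By the first condition, $h_k$ has modulus of continuity at most $\omega$. The same is then true of $h=\sup_kh_k$. By the second condition, $h\le1/32$, and the intervals $J_k=\{|x-x_k|\le2m\eps\}$ are pairwise disjoint. By \eqref{support}, $h_k$ vanishes for $x\notin J_k$. Define
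\[
D=D_0\setminus\bigcup_kZ_k=D_0\cap\{y>h\}.
\]
This set is open and is an intersection of pseudoconvex sets, so it is pseudoconvex. In $\{y<1/2\}$ its boundary is the graph of the maximum of $h$ and a locally Lipschitz function. In $\{y>1/32\}$ it coincides with $D_0$. Hence $bD$ has modulus of continuity $\omega$. Lines parallel to the $y$-axis meet $D$ and $\ol D$ in intervals, and those that meet $D$ pass through the convex slice $D_0\cap\{y=1\}\subset D$. So $D$ and $\Omega=B\setminus\ol D$ are connected.

\smallskip
\emph{Step 2: test forms.} Fix $q$, and consider those $k$ with $q_k=q$. Constants $C$ below do not depend on $k$. Let $\chi'(z')$ and $\chi''(z'')$ be smooth and supported in the unit balls, with $\int\chi'=1$ and with $\chi''=1$ for $|z''|\le1/2$. If $q=1$, there is no variable $z'$ and we put $\chi'=1$. Let $\theta(w)$ be smooth, supported in $\{|w|\le1/2\}$, and equal to $1$ for $|w|\le1/4$. Put
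\[
F(w)=(1+i\xi/m)^{-m},\qquad u_k=\chi'(z')\chi''(z'')\theta(w)F(w)\,d\bar z_1\wedge\dots\wedge d\bar z_{q-1}.
\]
The pole of $F$ is at $w_k=x_k+2im\eps$, and $|F|=(m/|\xi-im|)^m=(m\eps/|w-w_k|)^m$.

The disc $\{|\xi-im|<2m\}$ lies in $\{x\in J_k,\ y>0,\ |w|<1/8\}$. A point of $\Omega$ with $|z|\le2$ and with $w$ in this disc therefore satisfies $y\le h_k$. By \eqref{support}, it has $\re\xi\in I_{2\eta}(z'')$ and $\im\xi\le1$. In particular $u_k\in\ac^{0,q-1}(\Omega)$. Since $m\ge2$,
\[
\int_{-\infty}^1(1-t/m)^{-2m}dt\le16,\qquad
\int_{|\xi-im|\ge2m}\Big(\frac m{|\xi-im|}\Big)^{2m}dV(\xi)\le8\pi m4^{-m}.
\]
Hence, for $|z|\le2$,
\[
\int_{\{w:(z,w)\in\Omega\}}|F|^2\,dV(w)\le C\eps^2\big(|I_{2\eta}(z'')|+a/k\big).
\]
Only $\dbar\chi''$ and $\dbar\theta$ contribute to $\dbar u_k$. The first is supported in $\{1/2\le|z''|\le1\}$. On the support of the second we have $|F|\le(8m\eps)^m$. Lemma~\ref{overlap} and \eqref{epsilon} now give
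\begin{equation}\label{upper}
\|\dbar u_k\|^2_{L^2(\Omega)}\le C\eps^2a/k .
\end{equation}

Let $E=\{(z'',w):|z''|<1/2,\ y<h_k(z'',x)\}$. This set is open, connected and unbounded. The open set $\C^{q-1}\times E$ misses $D$, and hence misses $\ol D$. For a $(0,q-1)$-form $v$, let $Mv$ be the function on $E$ obtained by integrating the coefficient of $d\bar z_1\wedge\dots\wedge d\bar z_{q-1}$ over $z'\in\C^{q-1}$. Then $Mu_k=\theta F$. The set $E$ contains all points with $|z''|<1/2$, $\re\xi\in I_\eta(z'')$ and $-2<\im\xi<-1$. At these points $\theta=1$ and $|\xi|\le3$, so $|F|\ge e^{-3}$. Therefore
\begin{equation}\label{lower}
\|Mu_k\|^2_{L^2(E)}\ge e^{-6}\eps^2a .
\end{equation}

\smallskip
\emph{Step 3: the contradiction.} Suppose that $\dbar_{0,q-1}$ has closed range on $\Omega$. Then there is a $\dbar$-closed form $v$ on $\Omega$ with $\|u_k-v\|_{L^2(\Omega)}\le C\|\dbar u_k\|_{L^2(\Omega)}$. On the shell $S=B\setminus\ol B_5$ we have $u_k=0$, so $\|v\|_{L^2(S)}\le C\|\dbar u_k\|_{L^2(\Omega)}$.

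We claim that there is a $\dbar$-closed form $v'$ on $\Omega$, vanishing near $bB$, with
\[
\|v-v'\|_{L^2(\Omega)}\le C\|v\|_{L^2(S)} .
\]
If $q=1$, then $v$ extends holomorphically to $B$. The mean value and maximum principles show that $v'=0$ will do. If $q\ge2$, then $1\le q-1\le n-2$, and Theorem~\ref{vanish} applied to $S$ gives $v=\dbar\alpha$ on $S$ with $\|\alpha\|_{L^2(S)}\le C\|v\|_{L^2(S)}$. Take $v'=v-\dbar(\kappa\alpha)$, where $\kappa$ is a fixed smooth function equal to $0$ near $\ol B_5$ and to $1$ near $bB$.

Extend $v'$ by zero outside $B$. Integrate over $z'$ the coefficients of $\dbar v'=0$ that contain $d\bar z_1\wedge\dots\wedge d\bar z_{q-1}$. The derivatives in $z'$ integrate to zero, so $Mv'$ is holomorphic on $E$. It vanishes for large $|w|$, and hence identically. By the Cauchy--Schwarz inequality,
\[
\|Mu_k\|_{L^2(E)}=\|M(u_k-v')\|_{L^2(E)}\le C\|u_k-v'\|_{L^2(\Omega)}\le C\|\dbar u_k\|_{L^2(\Omega)} .
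\]
For large $k$ this contradicts \eqref{upper} and \eqref{lower}. The statement about the spectrum follows from Proposition~\ref{spectral}.
\end{proof}

\begin{rem}
In \cite[Remark~5.11]{FLS} it is asked whether the $\dbar$-Neumann Laplacian, or the classical Neumann Laplacian, has closed range when there are infinitely many pseudoconvex holes. In general neither does. In $B_1$, take disjoint closed cubes $Q_k\not\ni0$ of side $3\delta_k$ that converge to $0$. Divide $Q_k$ into $3^{2n}$ equal cubes. Discard the central one, and shrink each of the others about its center by the factor $1-\delta_k^3$. Let $D$ be the union of the interiors of all the shrunken cubes. Then $\Omega=B_6\setminus\ol D$ is connected and fat.

Let $u_k$ equal $1$ on the central cube of $Q_k$ and $0$ outside $Q_k$, with $|\nabla u_k|\le C/\delta_k$. Then $\|u_k\|^2_{L^2(\Omega)}\ge\delta_k^{2n}$, while $\|\nabla u_k\|^2_{L^2(\Omega)}\le C\delta_k^{2n+1}$. So the Poincar\'e inequality fails on $\Omega$, and the Neumann Laplacian does not have closed range. By the case $q=1$ of Step~3, neither $\dbar_{0,0}$ nor $\square_{0,1}$ has closed range.
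\end{rem}

\begin{rem}
Theorem~\ref{sharp} shows that the Lipschitz condition is optimal among conditions on the modulus of continuity of $bD$. We do not have a geometric description of the individual non-Lipschitz holes for which the gap persists. We also do not know whether the operator in Theorem~\ref{sobolev} can be chosen to be bounded on $L^2$ as well.
\end{rem}

\end{document}
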